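\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\advance\textwidth by 1.2in \advance\oddsidemargin by -.6in
\advance\evensidemargin by -.6in
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\subl}[1]{\subsection{}\label{#1}}

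\begin{document}
\title{Log-Concavity of Tensor Product Multiplicities in Category $\cO$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Kashiwara's crystals \cite{K} reduce the decomposition of a tensor product of integrable modules to a counting problem. Chari, Jakeli\'c and Moura \cite{CJM} did the same for the category $\cO$ of quantum $\mathfrak{sl}_2$ by means of branched crystals, and they left higher rank open. There one knows little even about the numbers that a crystal would have to count. The most basic of these are the multiplicities in
\[
V(\nu)\otimes M(\mu)\cong\bigoplus_\lambda P(\lambda)^{\oplus m(\lambda,\mu,\nu)},
\]
where $V(\nu)$ is simple and finite-dimensional, $M(\mu)$ is a projective Verma module, and the $P(\lambda)$ are the indecomposable projectives. They include the Littlewood--Richardson coefficients. For $\mathfrak{sl}_2$ they equal $1$ on an interval and $0$ elsewhere. In general they are alternating sums involving Kazhdan--Lusztig polynomials.

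In this paper we prove that for $\mathfrak{gl}_n$ these numbers are log-concave along roots in each of the three arguments, with $\lambda$ kept in one Weyl chamber (Theorem \ref{mainO}). For instance, for every root $\alpha$,
\[
m(\lambda,\mu,\nu)^2\ge m(\lambda,\mu,\nu+\alpha)\,m(\lambda,\mu,\nu-\alpha),
\]
and the integers $k$ with $m(\lambda,\mu,\nu+k\alpha)\ne0$ form an interval. The weights $\lambda,\mu$ need not be integral or regular. It follows that the $U(n)$-types of every irreducible admissible representation of $GL_n(\C)$ have log-concave multiplicities (Corollary \ref{complex}). We also prove that every finite-dimensional simple module for the quantum affine algebra of $\mathfrak{sl}_N$, and every tensor product of such modules, has a Lorentzian normalized character and log-concave multiplicities on restriction to $\mathbf U_q(\mathfrak{sl}_N)$ (Theorem \ref{affine}). We do not obtain a combinatorial rule for any of these numbers.

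The question whether multiplicities are log-concave is due to Okounkov \cite{O}. For Littlewood--Richardson coefficients in arbitrary directions the answer is negative \cite{CDW}. Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} obtained log-concavity along roots for Kostka numbers and for characters of Verma modules, using the Lorentzian polynomials of \cite{BH}. This has been extended to parabolic Verma modules \cite{KMS} and to skew Schur polynomials \cite{N,Zh}. In the language of Section 2, these last results concern the determinant of a Jacobi--Trudi matrix. We treat all of its Kazhdan--Lusztig immanants, which are known to be Schur positive \cite{Ha,RS}, and we treat their Schur coefficients as well as their monomial coefficients. The weight multiplicities considered in \cite[\S3.1]{HMMS} are a degenerate case of the numbers $m(\lambda,\mu,\nu)$; see \ref{remarks}.

As in \cite{HMMS}, we express multiplicities as intersection numbers. The cycle that occurs is of the kind obtained from characteristic cycles in \cite{BBM}. Characteristic cycles can be reducible in type $A$ \cite{KSa}, so the classical Hodge index theorem is not available. Our main tool is an index theorem which uses the simplicity of a perverse sheaf in place of the irreducibility of a variety. It is deduced from the Hodge--Riemann relations in the decomposition theorem \cite{Sa,dCM}. The use of these relations for a convolution of two Schubert sheaves is close to \cite{EW}, and index theorems involving Chern classes of positive bundles on ordinary varieties appear in \cite{RT}.

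The index theorem is proved in Section 1, for an arbitrary reductive group. In Section 2 we construct Schubert varieties whose intersection numbers are the coefficients of Kazhdan--Lusztig immanants, and we deduce log-concavity. Section 3 contains the applications to category $\cO$ and to quantum affine algebras.

\section{A Hodge index theorem for Schubert varieties}

Varieties are complex, sheaves and cohomology have rational coefficients, and functors are derived. We write $e(\cdot)$ for the Euler class of a vector bundle. A divisor class is a rational combination of first Chern classes of line bundles.

\subl{kappa}
Let $G$ be a connected reductive group, $Q$ a parabolic subgroup and $T\subset Q$ a maximal torus. Let $\fu$ be the nilradical of the opposite parabolic subalgebra. Let $X$ be a partial flag variety of $G$, and set $D=\dim X$ and $r=\dim\fu$.

Fix the closure $S\subset X$ of a $Q$-orbit, and let $K$ be its intersection complex, normalized to be perverse. For $\sigma\in X^T$, the cohomology of the stalk $K_\sigma$ lies in degrees congruent to $\dim S$ modulo $2$ \cite{KL}. Let $k_\sigma$ be its total dimension.

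\begin{prop}
There is a unique class $\kappa_T\in H_T^{2r}(X)$ whose restriction to every $\sigma\in X^T$ is $k_\sigma e_T(\fu)$.
\end{prop}

We denote its image in $H^{2r}(X)$ by $\kappa$.

\subl{index}
A \emph{positive pair} $(Y,\cN)$ consists of a smooth connected projective variety $Y$ and a globally generated vector bundle $\cN$ on $X\times Y$. Its dimension is
\[
d=D+\dim Y-r-\operatorname{rank}\cN .
\]
The following theorem is the geometric basis of the paper.

\begin{thm}
There is a sign $\varepsilon$ with the following property. Let $(Y,\cN)$ be a positive pair of dimension $d$ such that $\zeta=\varepsilon\kappa\,e(\cN)\in H^*(X\times Y)$ is nonzero. Then
\begin{enumerate}
\item[(i)] $\int\zeta\,\eta_1\cdots\eta_d>0$ for all ample classes $\eta_1,\dots,\eta_d$;
\item[(ii)] if $d=2$, the form $(u,u')\mapsto\int\zeta uu'$ on divisor classes has exactly one positive eigenvalue.
\end{enumerate}
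\end{thm}

The proofs of the proposition and the theorem occupy \ref{trans}--\ref{signs}.

\subl{trans}
Let $M=\fu\times X$, and let $i:X\to M$ be the zero section. Define $p,q:M\to X$ by
\[
p(\xi,x)=x,\qquad q(\xi,x)=\exp(\xi)x,
\]
and set $\cH=p^*K\otimes q^*K$. All of these are $T$-equivariant. Let $\beta:K\otimes K\to\Q_X[2D]$ be the equivariant pairing which makes $K$ self-dual.

\begin{lem}\hfill
\begin{enumerate}
\item[(i)] $\cH[r-D]$ is the intersection complex of the pure-dimensional variety $p^{-1}S\cap q^{-1}S$.
\item[(ii)] The morphism $\cH\to\mathcal Hom(p^*K,q^*K)[2D]$ induced by $\beta$ is an isomorphism.
\item[(iii)] $i^!\cH\cong\mathcal Hom(K,K)[2D-2r]$, equivariantly for $T$.
\end{enumerate}
\end{lem}

\begin{proof}
On $X\times X$, the complex $K\boxtimes K$ is the intersection complex of $S\times S$. It is isomorphic to $\mathcal Hom(\mathrm{pr}_1^*K,\mathrm{pr}_2^*K)[2D]$ by \cite[Proposition 3.4.4]{KSc}. The map
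\[
Q\times M\to X\times X,\qquad(g,\xi,x)\mapsto(x,g\exp(\xi)x),
\]
is smooth, because $(g,\xi)\mapsto g\exp(\xi)$ is an open embedding into $G$ and $G$ acts transitively on $X$. Both statements are therefore preserved, up to the usual shift, by pulling back along this map. Since $K$ is $Q$-equivariant, the pullbacks of $\mathrm{pr}_1^*K$ and $\mathrm{pr}_2^*K$ are isomorphic to the pullbacks of $p^*K$ and $q^*K$ from $M$. This gives (i) and (ii).

The map $q$ is smooth of relative dimension $r$, and $qi=pi=\mathrm{id}$. Hence
\[
i^!\mathcal Hom(p^*K,q^*K)=\mathcal Hom(K,i^!q^*K)=\mathcal Hom(K,K)[-2r],
\]
which proves (iii).
\end{proof}

\subl{square}
We now prove Proposition \ref{kappa}. Uniqueness holds because restriction to $X^T$ is injective on $H_T^*(X)$.

By Lemma \ref{trans}(iii), the identity of $K$ defines an equivariant class $\gamma$ of degree $2r-2D$ on $M$, with coefficients in $\cH$ and support in $X$. The pairing $\beta\otimes\beta$ gives a morphism $\cH\otimes\cH\to\Q_M[4D]$. Thus $\gamma\cup\gamma$ is a class of degree $4r$ with constant coefficients and support in $X$. If $\tau_\fu$ is the Thom class of $X\subset M$, we can write
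\begin{equation}\label{gg}
\gamma\cup\gamma=\kappa'\tau_\fu,\qquad\kappa'\in H_T^{2r}(X).
\end{equation}

Put $e=e_T(\fu)$, a nonzero element of $H_T^*(\mathrm{pt})$. Under Lemma \ref{trans}(ii), $\gamma$ corresponds to the composite
\[
p^*K\to i_*K\cong i_*i^!q^*K[2r]\to q^*K[2r].
\]
The automorphism $(\xi,x)\mapsto(\xi,\exp(\xi)x)$ of $M$ fixes $X$ and turns $q$ into the projection. Hence the restriction of this composite to $X$ is multiplication by $e$.

Fix $\sigma\in X^T$. By parity, $H_T^*(K_\sigma)$ is free over $H_T^*(\mathrm{pt})$, with a homogeneous basis $h_1,\dots,h_{k_\sigma}$ in degrees congruent to $\dim S$. Write the restriction of $\gamma$ to $(0,\sigma)$ as $\sum c_{jl}h_j\otimes h_l$, and set $b_{jl}=\beta(h_j,h_l)$. The previous paragraph says that the matrices $b$ and $c$ satisfy $bc=\pm e\cdot\mathrm{Id}$. The restriction of $\gamma\cup\gamma$ is therefore
\[
\pm\sum c_{jl}c_{j'l'}b_{jj'}b_{ll'}=\pm e\operatorname{tr}(bc)=\pm k_\sigma e^2 .
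\]
The signs depend only on the parities of the degrees, and so they are independent of $\sigma$. Since $\tau_\fu$ restricts to $e$, we may take $\kappa_T=\pm\kappa'$.\qed

\subl{saito}
We recall the result from Hodge theory that we need. Let $\pi:\cT\to Z$ be a projective morphism of smooth quasi-projective varieties. Let $\cG$ be the intersection complex of a pure-dimensional closed subvariety of $\cT$. For $z\in Z$, set
\[
A^j=\operatorname{Im}\bigl(H^j_{\pi^{-1}(z)}(\cT,\cG)\to H^j(\pi^{-1}(z),\cG)\bigr).
\]
By the decomposition theorem, $\pi_*\cG$ is a sum of shifts of simple perverse sheaves. If such a sheaf is not the skyscraper at $z$, its costalk at $z$ lies in positive degrees and its stalk lies in negative degrees. So $A^j$ is the multiplicity space of the skyscraper at $z$ in ${}^pH^j(\pi_*\cG)$, compatibly with the action of $H^2(\cT)$.

The following is the part of \cite[Th\'eor\`eme 5.3.1]{Sa} with support $\{z\}$; see also \cite[\S2]{dCM}.

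\begin{thm}
The $A^j$ are pure Hodge structures, and divisor classes act as morphisms $A^j\to A^{j+2}$ of type $(1,1)$. There is a perfect pairing $\langle\, ,\rangle:A^{-j}\times A^j\to\Q$, for which divisor classes are self-adjoint, such that the following hold for every $\pi$-ample class $\eta$ and every $j\ge0$.
\begin{enumerate}
\item[(i)] The map $\eta^j:A^{-j}\to A^j$ is an isomorphism.
\item[(ii)] If $a\in A^{-j}$ is a nonzero rational class of type $(l,l)$ and $\eta^{j+1}a=0$, then $(-1)^l\langle a,\eta^ja\rangle>0$.
\end{enumerate}
\end{thm}

\subl{onepair}
We first prove a weak form of Theorem \ref{index}.

\begin{lem}
Let $(Y,\cN)$ be a positive pair of dimension $d$ with $\kappa e(\cN)\ne0$, and set $\varphi(u)=\int\kappa e(\cN)u$. There is a sign $\varepsilon(Y,\cN)$ such that $\varepsilon(Y,\cN)\varphi(\eta^d)>0$ for all ample $\eta$. If $d=2$, the form $\varepsilon(Y,\cN)\varphi(uu')$ on divisor classes has exactly one positive eigenvalue.
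\end{lem}

\begin{proof}
Let $R=\operatorname{rank}\cN$, and let $\cT$ be the product of $\fu$ and the total space of $\cN^*$. As $\cN$ is globally generated, $\cN^*$ is a subbundle of the trivial bundle with fibre $H^0(\cN)^*$. This gives a projective morphism
\[
\pi:\cT\to\fu\times H^0(\cN)^* .
\]
Its fibre over $0$ is the zero section $X\times Y$, and ample classes on $X\times Y$ pull back to $\pi$-ample classes.

The projection $\cT\to M$ is smooth. Let $\cG$ be the pullback of $\cH$, shifted by $[r-D+\dim Y+R]$. It is an intersection complex by Lemma \ref{trans}(i). The Thom isomorphism for $\cN^*$ and Lemma \ref{trans}(iii) give
\[
H^j_{X\times Y}(\cT,\cG)\cong\Ext^{j+d}(K\boxtimes\Q_Y,K\boxtimes\Q_Y).
\]
Now $K\boxtimes\Q_Y[\dim Y]$ is the intersection complex of the irreducible variety $S\times Y$. So for $j=-d$ this space is one-dimensional. It is spanned by $v=\gamma\cup\tau$, where $\tau$ is the Thom class of $\cN^*$. Form the spaces $A^j$ of \ref{saito} for $z=0$. Then $A^{-d}$ is spanned by the image of $v$, which we also denote by $v$.

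The pairing on $\cH$ induces a morphism $\cG\otimes\cG\to\Q_\cT[2\dim\cT]$. The class $v\in H^{-d}_{X\times Y}(\cT,\cG)$ has compact support, so $a\mapsto\int_\cT v\cup a$ is a linear form on $H^d(X\times Y,\cG)$. Let $L$ be its restriction to $A^d$. By \eqref{gg} and the identity $\tau^2=e(\cN^*)\tau$,
\[
L(uv)=\pm\varphi(u),\qquad u\in H^{2d}(X\times Y),
\]
with a sign independent of $u$.

By Poincar\'e duality $\varphi\ne0$. Hence $A^d\ne0$, and Theorem \ref{saito}(i) shows that $A^{-d}$ and $A^d$ are both one-dimensional. Consequently $L$ is proportional to $\langle v,\cdot\,\rangle$, and
\[
\varphi(u)=C\langle v,uv\rangle
\]
for a constant $C\ne0$. The line $A^{-d}$ is of some type $(l,l)$. Also $A^{-d-2}=0$, so $A^{d+2}=0$ and $\eta^{d+1}v=0$. By Theorem \ref{saito}(ii), $\varphi(\eta^d)$ has the sign of $(-1)^lC$ for every ample $\eta$. We take this sign as $\varepsilon(Y,\cN)$.

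Suppose that $d=2$, and let $u$ be a divisor class with $\varphi(u\eta)=0$. Then $\eta uv=0$ in the line $A^2$. The class $uv\in A^0$ is rational of type $(l+1,l+1)$, so $(-1)^{l+1}\langle uv,uv\rangle\ge0$. This says that $\varepsilon(Y,\cN)\varphi(u^2)\le0$. The form is thus positive on $\eta$ and negative semidefinite on its orthogonal complement.
\end{proof}

\subl{signs}
It remains to compare the signs. Suppose that $d\ge1$ and that $\eta$ is the class of a very ample line bundle $\mathcal L$. Then $(Y,\cN\oplus\mathcal L)$ is a positive pair, and its linear form is $u\mapsto\varphi(\eta u)$. Evaluating at $\eta^{d-1}$ shows that this form is nonzero and that $\varepsilon(Y,\cN\oplus\mathcal L)=\varepsilon(Y,\cN)$. By induction, Theorem \ref{index}(i) holds with the sign $\varepsilon(Y,\cN)$. Passing to the limit, the corresponding weak inequality holds for nef classes.

Next apply this to the pair $(Y\times\PP^R,\cN\boxtimes\cO(1))$. If $\xi$ is the hyperplane class and $\eta$ is ample on $X\times Y$, then
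\[
\int\kappa\,e(\cN\boxtimes\cO(1))\,\xi^j\eta^{d+R-j}=\int_{X\times Y}\kappa\,c_j(\cN)\,\eta^{d+R-j}.
\]
These numbers are all nonnegative or all nonpositive. Those with $j=R$ and $j=0$ are nonzero by Lemma \ref{onepair}, so $\varepsilon(Y,\cN)=\varepsilon(Y,0)$. Finally, taking for $\eta$ a sum of ample classes on $X$ and on $Y$ shows that $\varepsilon(Y,0)=\varepsilon(\mathrm{pt},0)$. This completes the proof of Theorem \ref{index}.\qed

\subl{lorentz}
We recall some facts from \cite{BH}. A homogeneous polynomial of degree $d$ with positive coefficients is Lorentzian if each of its partial derivatives of order $d-2$ is a quadratic form with at most one positive eigenvalue. The Lorentzian polynomials are the limits of such polynomials. The normalization of $\sum c_\gamma z^\gamma$ is $\sum c_\gamma z^\gamma/\gamma!$.

\begin{cor}
Let $(Y,\cN)$ be a positive pair of dimension $d\ge0$, and let $\xi_1,\dots,\xi_N$ be nef classes. Then
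\[
\varepsilon\int\kappa\,e(\cN)(z_1\xi_1+\dots+z_N\xi_N)^d
\]
is a Lorentzian polynomial in $z_1,\dots,z_N$.
\end{cor}

\begin{proof}
By passing to the limit and rescaling, we may assume that the $\xi_j$ are very ample. If the polynomial is nonzero, its coefficients are positive by Theorem \ref{index}(i). Differentiating $d-2$ times amounts to adding $d-2$ of the corresponding line bundles to $\cN$, and then Theorem \ref{index}(ii) applies.
\end{proof}

\subl{string}
Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. By a root we mean a vector $e_i-e_j$ with $i\ne j$.

\begin{defn}
A nonnegative function $f$ on $\cD\subset\C^n$ is \emph{log-concave along roots} if the following holds whenever $\alpha$ is a root and $\nu,\nu+\alpha,\dots,\nu+k\alpha$ lie in $\cD$. The numbers $f_p=f(\nu+p\alpha)$ satisfy $f_p^2\ge f_{p-1}f_{p+1}$ for $0<p<k$, and the $p$ with $f_p\ne0$ form an interval.
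\end{defn}

If the normalization of $\sum c_\gamma z^\gamma$ is Lorentzian, then $\gamma\mapsto c_\gamma$ is log-concave along roots \cite[Theorem 2.25, Proposition 4.4]{BH}. We shall also need the following statement, in which the classes $x_j$ need not be nef.

\begin{prop}
Let $(Y,\cN)$ be a positive pair, and let $x_1,\dots,x_n$ be divisor classes on $X\times Y$. Let $\cD\subset\Z_{\ge0}^n$ be defined by some inequalities of the form $\gamma_i\ge\gamma_j$. Suppose that $x^\gamma$ is the Euler class of a globally generated bundle for each $\gamma\in\cD$. Then
\[
\gamma\mapsto\varepsilon\int\kappa\,e(\cN)x^\gamma
\]
is nonnegative and log-concave along roots on $\cD$.
\end{prop}

\begin{proof}
Nonnegativity is the case $d=0$ of Theorem \ref{index}(i).

Consider a segment in $\cD$ with endpoints $\gamma+ke_i$ and $\gamma+ke_j$. The set $\cD$ is convex and closed under componentwise minima. So it contains $\gamma+pe_i+qe_j$ for all $p,q\ge0$ with $p+q\le k$. We may assume that $|\gamma|+k$ is the dimension of the pair, since otherwise all the integrals vanish. Fix a very ample class $\eta$, and set
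\[
\zeta_{p,q}=\varepsilon\kappa\,e(\cN)\,x^\gamma x_i^px_j^q,\qquad I(p,q)=\int\zeta_{p,q}\,\eta^{k-p-q}.
\]
By Theorem \ref{index}, $I(p,q)\ge0$, with equality only if $\zeta_{p,q}=0$. Moreover, for $p+q\le k-2$ the form
\[
B_{p,q}(u,u')=\int\zeta_{p,q}\,\eta^{k-2-p-q}uu'
\]
has at most one positive eigenvalue. Its Gram matrix on $x_i,x_j$ has nonnegative entries, and hence nonpositive determinant. For $p+q=k-2$ this is the required inequality.

For the statement about zeros, it suffices to show that if $I(k,0)$ and $I(0,k)$ are positive, then all the $I(p,q)$ are positive. In that case $\zeta_{s,0}$ and $\zeta_{0,s}$ are nonzero, so $I(s,0)>0$ and $I(0,s)>0$ for all $s\le k$. Suppose that $I(p,q)=0$, with $p+q$ minimal and, subject to this, $p$ maximal. Then $p,q\ge1$, and the form $B=B_{p-1,q-1}$ satisfies
\[
B(x_i,x_i)>0,\qquad B(x_i,x_j)=0,\qquad B(x_j,x_j)\ge0 .
\]
Since $B$ is negative semidefinite on the orthogonal complement of $x_i$, the class $x_j$ lies in the radical of $B$. But $B(x_j,\eta)=I(p-1,q)>0$, a contradiction.
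\end{proof}

\section{Kazhdan--Lusztig immanants}

\subl{imm}
We write $h_k$, $\mathrm e_k$ and $s_\nu$ for the complete, elementary and Schur symmetric functions, and $\omega$ for the involution exchanging $h_k$ and $\mathrm e_k$. For $\gamma\in\Z^n$ let $h_\gamma=h_{\gamma_1}\cdots h_{\gamma_n}$, where $h_k=0$ for $k<0$. The Hall inner product $(h_\gamma,f)$ is the coefficient of $t^\gamma$ in $f(t_1,\dots,t_n)$.

Fix a partition of $\{1,\dots,n\}$ into subsets, which we call classes, and let $W\subset S_n$ be the subgroup preserving each class. Each class is an ordered set, so $W$ is a Coxeter group, a product of symmetric groups. Let $\ell$ be its length function and $P_{y,w}$ its Kazhdan--Lusztig polynomials. Call a vector in $\Z^n$ \emph{decreasing} or \emph{increasing} if it is weakly so on each class.

For $w\in W$, $a$ decreasing and $b$ increasing, define
\[
J_{w,a,b}=\sum_{y\in W}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,h_{a-yb},\qquad\text{where }(yb)_{y(j)}=b_j .
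\]
When $W=S_n$, these are the Kazhdan--Lusztig immanants of the Jacobi--Trudi matrix with entries $h_{a_i-b_j}$. The longest element gives a skew Schur function or zero. For general $W$ we obtain all products of such immanants. The Schur coefficients of $J_{w,a,b}$ are nonnegative by \cite{Ha,RS}.

The rest of this section is devoted to the following result.

\begin{thm}
Fix $w\in W$ and $N\ge1$. Let $\nu$ run over the partitions with at most $N$ parts, and let $J$ denote either $J_{w,a,b}$ or $\omega J_{w,a,b}$.
\begin{enumerate}
\item[(i)] For fixed $a$, the Schur coefficient $(J,s_\nu)$ is log-concave along roots as a function of $(b,\nu)\in\Z^{n+N}$, with $b$ increasing.
\item[(ii)] For fixed $b$, it is log-concave along roots as a function of $(-a,\nu)\in\Z^{n+N}$, with $a$ decreasing.
\item[(iii)] The normalization of $J(z_1,\dots,z_N)$ is Lorentzian.
\end{enumerate}
\end{thm}

Adding one constant to all entries of $a$ and $b$ does not change $J$. So we may assume that the finitely many vectors under consideration have positive entries.

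\subl{model}
Suppose first that $W=S_n$. The following construction is a variant of Zelevinsky's embedding of quiver orbit closures in flag varieties \cite{Ze}.

Let $m=\sum_i(a_i+1)$. Divide $\{1,\dots,m\}$ into consecutive blocks $Z_1,\dots,Z_n$ with $|Z_i|=a_i+1$, and let $v_i$ be the last element of $Z_i$. Let $E_i\subset\C^m$ be spanned by the basis vectors indexed by $Z_1\cup\dots\cup Z_i$. We take $G=GL_m$, with $T$ the diagonal torus and $Q$ the stabilizer of the flag $(E_i)$. Let $X$ be the variety of flags
\[
0=F_0\subset F_1\subset\dots\subset F_{2n}=\C^m
\]
whose successive quotients have dimensions $a_1,\dots,a_n,1,\dots,1$. Then $D-r=|a|$. The bundle $U=\C^m/F_n$ has rank $n$, and its Chern roots are
\[
x_j=c_1(F_{n+j}/F_{n+j-1}),\qquad1\le j\le n .
\]

Let $X'\subset X$ be the closed subvariety where $F_i\subset E_i$ for all $i\le n$. Let $X^\circ\subset X'$ be the open subset where $F_i=F_n\cap E_i$ for all $i\le n$.

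The subspaces $F_n$ occurring in $X^\circ$ form a single $Q$-orbit. One of them is spanned by the basis vectors other than those indexed by $v_1,\dots,v_n$. For this subspace, $U$ has a basis indexed by $v_1,\dots,v_n$, and the stabilizer $Q_0\subset Q$ acts on $U$ through the full upper triangular group. Hence
\[
X^\circ\cong Q\times^{Q_0}\mathrm{Fl}(U),
\]
and the $Q$-orbits $O_y\subset X^\circ$ correspond to the Schubert cells of $\mathrm{Fl}(U)$, indexed by $y\in S_n$. We take $S$ to be the closure of $O_w$ in $X$. Then $S\subset X'$, and by \cite{KL} the stalks of $K$ along $O_y$ have total dimension $P_{y,w}(1)$.

For general $W$ we make this construction for each class, and take the products of the groups and of the varieties. We then write $U$ and $F_n$ for the direct sums of the corresponding bundles on the factors. We obtain divisor classes $x_1,\dots,x_n$, the Chern roots of $U$, and a class $\kappa$ which is the product of those of the factors.

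\subl{formula}
\begin{prop}
There is a sign, depending only on $w$ and $a$, such that for every polynomial $g$
\[
\int_X\kappa\,g(x_1,\dots,x_n)=\pm\sum_{y\in W}(-1)^{\ell(y)}P_{y,w}(1)\,[t^a]\,g(t_{y(1)},\dots,t_{y(n)}).
\]
Here $[t^a]$ denotes the coefficient of $t^a$. In particular, for $b$ increasing and nonnegative and for $f$ symmetric,
\begin{equation}\label{key}
\int_X\kappa\,x^bf(x)=\pm(J_{w,a,b},f).
\end{equation}
\end{prop}

\begin{proof}
Both sides of the first formula factor over the classes when $g$ is a monomial, so we may assume that $W=S_n$. We may also assume that $g$ is homogeneous of degree $|a|$, since both sides vanish in other degrees.

Let $\theta_1,\dots,\theta_m$ be the weights of $T$ on $\C^m$. For $I\subset\{1,\dots,m\}$, let $\Delta(I)$ be the product of $\theta_v-\theta_u$ over all $u<v$ in $I$, and put $\Delta=\Delta(\{1,\dots,m\})$. A fixed point of $X$ is an ordered set partition
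\[
\sigma=(I_1,\dots,I_n,\{u_1\},\dots,\{u_n\}),\qquad|I_i|=a_i .
\]
Let $\sgn(\sigma)$ be the sign of the permutation which lists these sets in turn, each in increasing order. Then
\[
e_T(\fu)=\frac{\Delta}{\prod_i\Delta(Z_i)},\qquad e_T(T_\sigma X)=\frac{\sgn(\sigma)\,\Delta}{\prod_i\Delta(I_i)} .
\]
The localization formula and Proposition \ref{kappa} give
\begin{equation}\label{loc}
\Bigl(\int_X\kappa\,g(x)\Bigr)\prod_i\Delta(Z_i)=\sum_\sigma k_\sigma\sgn(\sigma)\,g(\theta_{u_1},\dots,\theta_{u_n})\prod_i\Delta(I_i).
\end{equation}

Give the elements of each block $Z_i$ the exponents $0,1,\dots,a_i$ in increasing order. We compare the coefficients of the resulting monomial in \eqref{loc}. On the left the coefficient is the integral.

Suppose that $\sigma$ contributes on the right. Since $k_\sigma\ne0$, we have $\sigma\in X'$, that is, $I_i\subset Z_1\cup\dots\cup Z_i$ for all $i$. The variables indexed by $I_i$ occur only in $\Delta(I_i)$, so the exponents of the elements of $I_i$ must be $0,\dots,a_i-1$. We claim that $I_i=Z_i\setminus\{v_i\}$. If this is known for smaller indices, then $I_i\subset\{v_1,\dots,v_{i-1}\}\cup Z_i$. For $j\le i$ the exponent of $v_j$ is $a_j\ge a_i$, so $v_j\notin I_i$. The claim follows.

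Thus $u_j=v_{y(j)}$ for some $y\in S_n$, and $\sigma\in O_y$. For this point $k_\sigma=P_{y,w}(1)$, and $\sgn(\sigma)$ is $(-1)^{\ell(y)}$ times a sign independent of $y$. Each $\Delta(I_i)$ contributes the coefficient $1$. Writing $t_i=\theta_{v_i}$, we obtain the first formula.

For $g=x^bf(x)$, the coefficient $[t^a]\,g(t_{y(1)},\dots,t_{y(n)})$ equals $[t^{a-yb}]f=(h_{a-yb},f)$. This gives \eqref{key}.
\end{proof}

\subl{proofimm}
We now prove Theorem \ref{imm}. If $W=S_n$, the quotient $\C^m/F_{n+j-1}$ is globally generated and has Euler class $x_j\cdots x_n$. It follows that, for any $W$, the monomial $x^b$ is the Euler class of a globally generated bundle whenever $b$ is increasing and nonnegative.

The bundles $F_n^*$ and $U$ are globally generated, and
\[
c_k(F_n^*)=h_k(x),\qquad c_k(U)=\mathrm e_k(x).
\]
Let $\cV=F_n^*$ if $J=J_{w,a,b}$, and let $\cV=U$ if $J=\omega J_{w,a,b}$. Let $R$ be the rank of $\cV$. In both cases \eqref{key} says that
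\begin{equation}\label{key2}
\int_X\kappa\,x^b\,c_{\gamma_1}(\cV)\cdots c_{\gamma_N}(\cV)=\pm(J,h_\gamma).
\end{equation}

For (i), let $Y$ be the variety of flags $V_1\subset\dots\subset V_N\subset\C^{R+N}$ with $\dim V_i=i$. Set $\xi_i=c_1((V_i/V_{i-1})^*)$ and $\cN=\cV\boxtimes V_N^*$. The pair $(Y,\cN)$ is positive. For $\gamma_1\ge\dots\ge\gamma_N\ge0$, the monomial $\xi^\gamma$ is the Euler class of a sum of copies of the globally generated bundles $V_i^*$.

The variety $Y$ is a tower of projective bundles, and the integral over $Y$ of a polynomial $g(\xi)$ is the coefficient of $(\xi_1\cdots\xi_N)^{R+N-1}$ in $g\prod_{i<j}(\xi_j-\xi_i)$. Also
\[
e(\cN)=\prod_i\sum_kc_k(\cV)\,\xi_i^{R-k}.
\]
With $\delta=(N-1,\dots,1,0)$, the pushforward of $e(\cN)\xi^{\nu+\delta}$ to $X$ is therefore $\det\bigl(c_{\nu_i-i+j}(\cV)\bigr)$. By \eqref{key2} and the Jacobi--Trudi formula,
\[
\varepsilon\int_{X\times Y}\kappa\,e(\cN)\,x^b\xi^{\nu+\delta}=\pm(J,s_\nu).
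\]
The left side is nonnegative by Proposition \ref{string}, and $(J,s_\nu)$ is nonnegative, so the two are equal. Part (i) is now Proposition \ref{string} applied to the classes $x_1,\dots,x_n,\xi_1,\dots,\xi_N$.

Since $P_{y,w}=P_{y^{-1},w^{-1}}$, we have $J_{w,a,b}=J_{w^{-1},-b,-a}$. Hence (ii) follows from (i).

For (iii), we may assume that $d=|a|-|b|\ge0$. Let $Y=(\PP^R)^N$, with hyperplane classes $\xi_1,\dots,\xi_N$. Let $\cN$ be the sum of the bundles $\cV\otimes\cO(\xi_i)$ and of a globally generated bundle with Euler class $x^b$. This positive pair has dimension $d$. The pushforward of $e(\cN)\xi^\gamma$ to $X$ is $x^b\prod_ic_{\gamma_i}(\cV)$. So by \eqref{key2},
\[
\frac{\varepsilon}{d!}\int\kappa\,e(\cN)(z_1\xi_1+\dots+z_N\xi_N)^d=\pm\sum_\gamma(J,h_\gamma)\frac{z^\gamma}{\gamma!}.
\]
The left side is Lorentzian by Corollary \ref{lorentz}. The sum on the right is the normalization of $J(z_1,\dots,z_N)$, and its coefficients are nonnegative. This proves (iii).\qed

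\section{The category $\cO$ and quantum affine algebras}

\subl{setup}
We work in the category $\cO$ of $\mathfrak{gl}_n$; the facts recalled here can be found in \cite{Hu}. Weights are elements of $\C^n$. We set $\rho=(n-1,\dots,1,0)$ and $y\cdot\lambda=y(\lambda+\rho)-\rho$. Let $M(\lambda)$, $L(\lambda)$ and $P(\lambda)$ be the Verma module, its simple quotient and their projective cover. For $\nu\in\Z^n$ with $\nu_1\ge\dots\ge\nu_n$, let $V(\nu)=L(\nu)$. Its dual is $V(\nu^*)$, where $\nu^*=(-\nu_n,\dots,-\nu_1)$.

A weight $\mu$ is \emph{dominant} if $(\mu+\rho,\alpha)\notin\Z_{<0}$ for all positive roots $\alpha$. In that case $M(\mu)$ is projective, and we define $m(\lambda,\mu,\nu)$ by
\[
V(\nu)\otimes M(\mu)\cong\bigoplus_\lambda P(\lambda)^{\oplus m(\lambda,\mu,\nu)}.
\]
For any weight $\lambda$, set
\[
\Phi(\lambda)=\{\alpha>0:(\lambda+\rho,\alpha)\in\Z_{>0}\}.
\]
Among integral weights, the sets on which $\Phi$ is constant are the upper closures of the Weyl chambers.

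Declare $i$ and $j$ to be in the same class if $\lambda_i-\lambda_j\in\Z$, and let $W$ be the corresponding group of \ref{imm}. Write $\lambda=w\cdot\lambda_0$, where $\Phi(\lambda_0)=\emptyset$ and $w\in W$ is as short as possible. Then $\Phi(\lambda)$ consists of the positive roots $\alpha$ of $W$ with $w^{-1}\alpha<0$. So $W$ and $\Phi(\lambda)$ determine $w$. The Kazhdan--Lusztig character formula \cite{BB,BK}, extended to all weights by \cite{So1} and the translation principle, is
\begin{equation}\label{KL}
\ch L(\lambda)=\sum_{y\in W}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\ch M(y\cdot\lambda_0).
\end{equation}

\subl{mainO}
\begin{thm}
When the other two arguments are fixed, $m(\lambda,\mu,\nu)$ is log-concave along roots
\begin{enumerate}
\item[(i)] in $\nu$, on the set of $\nu\in\Z^n$ with $\nu_1\ge\dots\ge\nu_n$;
\item[(ii)] in $\mu$, on the set of dominant weights;
\item[(iii)] in $\lambda$, on any set on which $\Phi(\lambda)$ is constant.
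\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\lambda-\mu\in\Z^n$, since otherwise the multiplicity is zero along the whole segment. As $M(\mu)$ is the projective cover of $L(\mu)$,
\begin{equation}\label{hom}
m(\lambda,\mu,\nu)=\dim\Hom(V(\nu)\otimes M(\mu),L(\lambda))=[V(\nu^*)\otimes L(\lambda):L(\mu)].
\end{equation}
The only Verma module in which $L(\mu)$ occurs is $M(\mu)$. So \eqref{hom} is the coefficient of $\ch M(\mu)$ when $\ch V(\nu^*)\ch L(\lambda)$ is expanded in Verma characters. By \eqref{KL},
\[
m(\lambda,\mu,\nu)=\sum_{y\in W}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\dim V(\nu^*)_{\mu-y\cdot\lambda_0}.
\]

Choose $z\in\C^n$, constant on each class, with $\mu-z\in\Z^n$. Let $\mathbf 1=(1,\dots,1)$. Choose an integer $k$ so large that $\nu^*+k\mathbf 1$ is a partition for all $\nu$ under consideration. Set
\[
a=\mu+\rho-z+k\mathbf 1,\qquad b=\lambda_0+\rho-z .
\]
Then $a$ is decreasing and $b$ is increasing. For a partition $\pi$ we have $\dim V(\pi)_\gamma=(h_\gamma,s_\pi)$, and hence
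\[
m(\lambda,\mu,\nu)=(J_{w,a,b},\,s_{\nu^*+k\mathbf 1}).
\]
Moving $\nu$ or $\mu$ along a root moves $\nu^*$ or $a$ along a root. Moving $\lambda$ along a root $\alpha$ with $\Phi(\lambda)$ fixed leaves $W$ and $w$ unchanged, and moves $b$ along the root $w^{-1}\alpha$. All three statements therefore follow from Theorem \ref{imm}.
\end{proof}

The theorem also describes the tensor products of finite-dimensional modules with simple Verma modules. If $\Phi(\mu)=\emptyset$, then $V(\nu)\otimes M(\mu)$ is a tilting module. By \cite{So2}, the linear map $\ch M(\lambda)\mapsto\ch M(-\lambda-2\rho)$ sends the character of the indecomposable tilting module of highest weight $\lambda$ to $\ch P(-\lambda-2\rho)$. So the multiplicity of that tilting module in $V(\nu)\otimes M(\mu)$ is $m(-\lambda-2\rho,-\mu-2\rho,\nu^*)$.

\subl{complex}
\begin{cor}
For every irreducible admissible representation of $GL_n(\C)$, the multiplicity of the $U(n)$-type $V(\nu)$ is log-concave along roots as a function of $\nu$.
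\end{cor}

\begin{proof}
The representation corresponds to a simple Harish-Chandra bimodule for $\mathfrak{gl}_n$. By \cite{BG} and \cite[Chapter 6]{J}, this is the bimodule of adjointly finite linear maps $M(\mu)\to L(\lambda)$, for some $\lambda$ and some dominant $\mu$. The multiplicity of $V(\nu)$ in it is $\dim\Hom(V(\nu)\otimes M(\mu),L(\lambda))$. Now use \eqref{hom} and Theorem \ref{mainO}(i).
\end{proof}

\subl{affine}
Let $q\in\C^\times$ not be a root of unity. We consider finite-dimensional modules of type $1$ for $\mathbf U_q(\widehat{\mathfrak{sl}}_N)$. The restriction of a fundamental module to $\mathbf U_q(\mathfrak{sl}_N)$ has character $\mathrm e_k(z_1,\dots,z_N)$, where $0<k<N$ and $z_1\cdots z_N=1$.

We use two known facts. First, every simple module is a tensor product of simple modules, each of which has its spectral parameters in a single $q^2$-lattice \cite{C,CP}. Second, the class of a module of the latter kind in the Grothendieck ring has the form
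\[
\sum_{y\in S_n}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\prod_{j=1}^n[V_{b_j,\,a_{y(j)}}],
\]
for some $n$, some $w\in S_n$, a decreasing $a$ and an increasing $b$. Here $V_{i,j}$ is a fundamental module with character $\mathrm e_{j-i}$ if $0<j-i<N$. It is the trivial module if $j-i\in\{0,N\}$, and it is zero otherwise. See \cite{A} and \cite[\S5]{CDFL}.

It follows that the character of any tensor product $V$ of simple modules is represented by a homogeneous polynomial
\[
\chi_V=(\omega J_{w,a,b})(z_1,\dots,z_N)
\]
for suitable $W$, $w$, $a$ and $b$.

\begin{thm}
Let $V$ be a tensor product of finite-dimensional simple $\mathbf U_q(\widehat{\mathfrak{sl}}_N)$-modules of type $1$.
\begin{enumerate}
\item[(i)] The normalization of $\chi_V$ is Lorentzian. In particular, the weight multiplicities of $V$ are log-concave along roots.
\item[(ii)] The multiplicity in $V$ of the simple $\mathbf U_q(\mathfrak{sl}_N)$-module of highest weight $\nu$ is log-concave along roots as a function of $\nu$.
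\end{enumerate}
\end{thm}

\begin{proof}
A weight of $\mathfrak{sl}_N$ has at most one lift to $\Z^N$ with coordinate sum $\deg\chi_V$. The two kinds of multiplicities are the monomial and the Schur coefficients of $\chi_V$ at these lifts. They vanish if there is no lift, or if the lift has a negative entry. On a segment, the lifts without negative entries form a subsegment. So (i) and (ii) follow from parts (iii) and (i) of Theorem \ref{imm}, respectively.
\end{proof}

\subl{remarks}
We end with some remarks on the scope of Theorem \ref{mainO}.

If $L(\lambda)$ and $L(\mu)$ are finite-dimensional, then $m(\lambda,\mu,\nu)$ is the Littlewood--Richardson coefficient $c_{\mu\nu}^\lambda$, by \eqref{hom}. In general, Weyl's character formula gives
\[
m(\lambda,\mu,\nu)=\sum_{y\in S_n}\sgn(y)\dim L(\lambda)_{\mu-y\cdot\nu^*}.
\]
If $\mu-\nu^*$ stays in a fixed finite set and $\nu$ is far from the walls, only $y=1$ contributes. This is the sense in which the weight multiplicities of $L(\lambda)$ are a degenerate case. Since weight multiplicities are not log-concave along roots in other types \cite{HMMS,KMS}, the restriction to type $A$ is necessary.

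For $\mathfrak{sl}_2$, the theorem amounts to the fact that the summands of $V(r)\otimes M(s)$ listed in \cite[\S3.5]{CJM} are multiplicity free and occur in unbroken ranges. The same list shows that $M(\mu)$ cannot be replaced by an arbitrary indecomposable projective. In the notation of that paper, the projective module $T(1)$ occurs in $V(r)\otimes T(1)$ with multiplicities $1,1,2$ for $r=0,2,4$.

\end{document}
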